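\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HC}{\mathcal{H}_{\mathrm{HC}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\g}{\gamma}
\renewcommand{\d}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\dd}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Im}{\mathrm{Im}}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\hat}{\widehat}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
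\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\title[Singular limits of the line bundle mean curvature flow]{Singular limits of the line bundle mean curvature flow on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limit of the line bundle mean curvature flow with hypercritical initial data on a compact K\"ahler manifold of any dimension, with no stability or semipositivity assumption. The flow converges weakly on the whole manifold, and smoothly outside a proper analytic subset, to a K\"ahler current that does not depend on the initial data. This current solves the deformed Hermitian--Yang--Mills equation with a phase given by a min-max formula, which equals the topological phase exactly when approximate smooth subsolutions exist. On surfaces, the singularities lie on finitely many negative curves and the limit is described by a Zariski decomposition.
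\end{abstract}

\maketitle

%==============Section 1==========================
\section{Introduction}
Let $(X,\a)$ be a connected compact K\"ahler manifold of dimension $n\geq2$, and let $\hat F$ be a smooth closed real $(1,1)$-form. Write $F_\phi:=\hat F+\dd\phi$, and let $\lambda_1\geq\dots\geq\lambda_n$ be the eigenvalues of $F_\phi$ with respect to $\a$. The {\it Lagrangian phase} and the space of {\it hypercritical} potentials are
\[
\Theta_\a(\phi):=\sum_{i=1}^n\arctan\lambda_i,\qquad
\HC:=\Big\{\phi\in C^\infty(X;\R)\ \Big|\ \Theta_\a(\phi)>(n-1)\frac\pi2\Big\}.
\]
Suppose that $\HC\neq\emptyset$. Then $Z:=\int_X(\a+\ii\hat F)^n$ is nonzero and has an argument $\hat\Theta\in((n-1)\frac\pi2,n\frac\pi2)$. The {\it deformed Hermitian--Yang--Mills (dHYM) equation} $\Theta_\a(\phi)=\hat\Theta$ has its origin in mirror symmetry \cite{LYZ00,MMMS00}. Its solutions are the stationary points of the {\it line bundle mean curvature flow} (LBMCF) of Jacob--Yau \cite{JY17},
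\begin{equation}\label{LBMCF}
\p_t\phi=\Theta_\a(\phi)-\hat\Theta .
\end{equation}
For $\phi_0\in\HC$ the flow exists for all time \cite{JY17,Tak21}. Smooth solvability of the equation is governed by subsolutions and by numerical stability conditions \cite{CJY20,Che21}. When these fail, the flow must degenerate as $t\to\infty$.

Takahashi \cite[Theorem 1.1]{Tak21} described the degeneration when $n=2$ and $\cot\hat\Theta\,\a+\hat F\geq0$: the flow converges to a bounded weak solution, smoothly outside finitely many negative curves. Chan--Jacob \cite{CJ23} later constructed finite and infinite time singularities of \eqref{LBMCF} under Calabi symmetry. Most other progress concerns the elliptic equation and the cotangent flow of Fu--Yau--Zhang \cite{FYZ24}. At the boundary of stability, Murakami \cite{Mur24,Mur26} proved that the cotangent flow converges to a weak solution in the sense of currents. Fu--Yau--Zhang--Zhang \cite{FYZZ26} obtained a bounded solution, smooth outside a divisor, when a smooth semisubsolution exists. In the unstable case, Datar--Mete--Song \cite{DMS23} constructed a canonical weak solution with a modified phase on surfaces. They showed that it is the limit of the cotangent flow for certain symmetric data on the blowup of $\mathbb P^2$, and proposed a similar picture in all dimensions. For the $J$-equation and the $J$-flow, Liu \cite{Liu26} has recently proved existence, partial regularity and convergence in all dimensions, and has suggested that the dHYM equation may admit a similar treatment.

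The purpose of this paper is to remove both the restriction on the dimension and the semipositivity assumption from Takahashi's theorem. The phase of the limit turns out to be
\[
\Theta_*:=\inf_{\phi\in\HC}\max_X\Theta_\a(\phi)\ \geq\ \hat\Theta,
\]
a version of the sup-slope of Guo--Song \cite{GS24}. For an $\hat F$-plurisubharmonic (PSH) function $u$, we define $\Theta_\a(u)$ almost everywhere by using the absolutely continuous part $(F_u)_\ac$ of the current $F_u$. Brackets $\langle\cdot\rangle$ denote non-pluripolar products.

\begin{thm}\label{main}
Let $(X,\a)$ be a connected compact K\"ahler manifold of dimension $n\geq2$, and let $\hat F$ be a closed real $(1,1)$-form with $\HC\neq\emptyset$.
\begin{enumerate}
\item There is exactly one $\hat F$-PSH function $u_*$ with $\sup_Xu_*=0$ and $\Theta_\a(u_*)\geq\Theta_*$ almost everywhere. The current $F_{u_*}$ is a K\"ahler current, and
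\begin{equation}\label{weakeq}
\Im\Big(e^{-\ii\Theta_*}\big\langle(\a+\ii F_{u_*})^n\big\rangle\Big)=0\quad\text{on }X.
\end{equation}
\item There is a proper analytic subset $Y\subset X$ such that $u_*$ is smooth with $\Theta_\a(u_*)=\Theta_*$ on $X\setminus Y$, and such that for every $\phi_0\in\HC$ the solution of \eqref{LBMCF} satisfies
\[
\phi_t-\sup_X\phi_t\longrightarrow u_*\quad\text{in }L^1(X)\text{ and in }C^\infty_\loc(X\setminus Y)
\]
as $t\to\infty$. In particular, $F_{\phi_t}\to F_{u_*}$ as currents on $X$.
\item If $u_*$ is bounded, then $\Theta_*=\hat\Theta$, and $\phi_t$ itself is uniformly bounded and converges in the same sense to $u_*$ plus a constant.
\end{enumerate}
\end{thm}

The next result tells us when the limit has the topological phase. It is an analytic counterpart of the characterizations of semistability by minimal slopes in \cite{DMS23} (surfaces) and \cite{Fu26} (the $J$-equation).

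\begin{thm}\label{semistable}
In the setting of Theorem \ref{main}, the following are equivalent.
\begin{enumerate}
\item[(a)] $\Theta_*=\hat\Theta$.
\item[(b)] For every $\e>0$ there is $\phi\in\HC$ with $\Theta_\a(\phi)\geq\hat\Theta-\e$.
\item[(c)] For every $\e>0$ there is a smooth $\phi$ with $F_\phi>0$ and $\sum_{i\neq k}\arctan\lambda_i\geq\hat\Theta-\frac\pi2-\e$ for all $k$.
\end{enumerate}
\end{thm}

On surfaces, $\Theta_*$ and $Y$ can be computed from cohomology.

\begin{cor}\label{surface}
Let $n=2$ and $\HC\neq\emptyset$. Then $\xi:=-\cot\Theta_*$ is the largest real number with $\vol([\hat F]-\xi[\a])=(1+\xi^2)[\a]^2$. Let $[\hat F]-\xi[\a]=\cP+\{N\}$ be the Zariski decomposition, with $\cP$ nef and $N$ an effective $\R$-divisor.
\begin{enumerate}
\item One can take for $Y$ the union of the irreducible curves $C$ with $\cP\cdot C=0$. They are finite in number and have negative self-intersection.
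\item We have $F_{u_*}=\xi\a+R+[N]$, where $R\in\cP$ is a positive current with minimal singularities and $\langle R^2\rangle=(1+\xi^2)\a^2$.
\item If $\cot\hat\Theta[\a]+[\hat F]$ is nef, then $\Theta_*=\hat\Theta$ and $N=0$. Otherwise $\Theta_*>\hat\Theta$ and $N\neq0$. If this class has a smooth semipositive representative, then $u_*$ is bounded.
\end{enumerate}
\end{cor}

Thus on surfaces the flow converges to the current of Datar--Mete--Song. The last assertion, together with Theorem \ref{main} (3), gives back Takahashi's theorem. We work in the hypercritical range throughout, as in \cite{Tak21}, whereas \cite{Mur26,FYZZ26} treat boundary cases in the larger supercritical range. For $n\geq3$ we do not identify $Y$ numerically, nor do we compare $\Theta_*$ with the birational minimal angle of \cite{DMS23}.

The outline of the proof is parallel to that of \cite{Liu26}. One defines a threshold by singular subsolutions, shows that extremal subsolutions solve the equation, compares them by strict convexity, and uses a strict subsolution as a barrier in a second order estimate of the type in \cite{SW08,Tak21}. In \cite{Liu26} the rigidity and the barrier come from Bergman kernel approximation, birational models and mass concentration. Here both come from one mass inequality, Proposition \ref{morse}, which we prove with an auxiliary monotone flow. The resulting barrier is merely an $\hat F$-PSH function, and we never regularize it globally. It gives $L^p$ bounds for the eigenvalues outside the zero set of a multiplier ideal, and a local maximum principle turns them into pointwise bounds.

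Section \ref{background} collects facts about the phase operator and singular subsolutions. Section \ref{longtime} proves long time existence for a family of flows that includes \eqref{LBMCF}. The barrier is constructed in Section \ref{barrier}, and Theorem \ref{main} is proved in Section \ref{convergence}. Section \ref{applications} contains the proofs of Theorem \ref{semistable} and Corollary \ref{surface}, and an unstable example.

%==============Section 2==========================
\section{Background and notation}\label{background}
We refer to \cite{Dem,GZ17} for standard pluripotential theory. In particular, the $\hat F$-PSH functions with supremum zero form a compact subset of $L^1(X)$, and $\sup_X$ is continuous on $\hat F$-PSH functions in the $L^1$ topology. Our statements are therefore unaffected by a change of $\hat F$ within its class, and we assume from now on that $0\in\HC$.

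\subsection{Formulas}
We identify real $(1,1)$-forms with Hermitian matrices by means of $\a$-unitary frames. For $A\geq0$ with eigenvalues $\lambda_1\geq\dots\geq\lambda_n$, put
\[
\theta:=\sum_{i=1}^n\arccot\lambda_i,\quad P:=\sum_{i=2}^n\arccot\lambda_i,\quad
\sigma:=\sum_{i=1}^n\lambda_i,\quad v:=\prod_{i=1}^n\sqrt{1+\lambda_i^2}.
\]
Then $0<P<\theta\leq2P$. Both $\theta$ and $P$ are symmetric, convex and nonincreasing functions of the unordered eigenvalues, so they are convex and nonincreasing in $A\geq0$. At a diagonal matrix $A$ we have
\begin{equation}\label{hessian}
D\theta(B)=-\sum_i\frac{B_{i\bar i}}{1+\lambda_i^2},\qquad
D^2\theta(B,B)=\sum_{i,j}\frac{(\lambda_i+\lambda_j)|B_{i\bar j}|^2}{(1+\lambda_i^2)(1+\lambda_j^2)}.
\end{equation}
In particular $\theta$ is strictly convex on $\{A>0\}$. With
\[
\hat\theta:=n\frac\pi2-\hat\Theta,\qquad\theta_*:=n\frac\pi2-\Theta_*=\sup_{\phi\in\HC}\min_X\theta(F_\phi),
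\]
the flow reads $\p_t\phi=\hat\theta-\theta(F_\phi)$, and $\phi\in\HC$ means that $F_\phi>0$ and $\theta(F_\phi)<\frac\pi2$. The linearization of $-\theta(F_\phi)$ is $\Delta_\eta=\eta^{i\bar j}\p_i\p_{\bar j}$, where $\eta_{i\bar j}=(1+\lambda_i^2)\d_{ij}$ in a unitary frame diagonalizing $F_\phi$.

For $\b\in\R$ we set $H_\b:=v\sin(\b-\theta)$. Then
\begin{equation}\label{Hbeta}
H_\b(A)\,\a^n=\Im\big(e^{\ii\b}(A-\ii\a)^n\big),\qquad
\int_XH_\b(F_\phi)\,\a^n=|Z|\sin(\b-\hat\theta).
\end{equation}
Taking $\b=\hat\theta$ gives $\min_X\theta(F_\phi)\leq\hat\theta\leq\max_X\theta(F_\phi)$ for $\phi\in\HC$. Hence $\theta_*\leq\hat\theta$.

Fix $\theta_0$ with $\max_X\theta(\hat F)<\theta_0<\frac\pi2$, and let $\cU:=\{A\geq\cot\theta_0\,\a\}$. On $\cU$ we have
\begin{equation}\label{onU}
\frac{\lambda_i^2}{1+\lambda_i^2}\geq\cos^2\theta_0,\qquad \det A\leq v\leq\frac{\det A}{\cos^n\theta_0}.
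\end{equation}
We will use the following perturbation of $\theta$:
\[
G_\d:=\theta-\frac\d\sigma,\qquad0\leq\d\leq\d_0:=\frac12\cos^4\theta_0.
\]

\begin{lem}\label{G}
On $\cU$, the function $G_\d$ is convex and satisfies
\[
P\leq G_\d\leq\theta,\qquad\frac1{2(1+\lambda_i^2)}\leq-\frac{\p G_\d}{\p\lambda_i}\leq1.
\]
\end{lem}
\begin{proof}
By \eqref{onU}, $\arccot\lambda_1\geq\lambda_1/(1+\lambda_1^2)\geq\d/\sigma$ and $\d/\sigma^2\leq\frac12(1+\lambda_i^2)^{-1}$. This gives the inequalities. By \eqref{hessian}, \eqref{onU} and the Cauchy--Schwarz inequality,
\[
D^2\theta(B,B)\geq2\cos^4\theta_0\sum_i\frac{B_{i\bar i}^2}{\lambda_i^3}
\geq2\cos^4\theta_0\frac{(\sum_iB_{i\bar i})^2}{\sigma^3}=\cos^4\theta_0\,D^2(\sigma^{-1})(B,B),
\]
which gives the convexity.
\end{proof}

\subsection{Singular subsolutions}
Call a set $\cK$ of semipositive Hermitian matrices {\it admissible} if it is closed, convex, unitarily invariant and stable under addition of semipositive matrices. A {\it $\cK$-subsolution} is an $\hat F$-PSH function $u\not\equiv-\infty$ with $(F_u)_\ac\in\cK$ almost everywhere. The set $\cU$ is admissible, and for $0<\b<\theta_0$ so are
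\[
\cK_\d(\b):=\{A\in\cU\mid G_\d(A)\leq\b\},\qquad\Gamma(\b):=\{A\geq0\mid P(A)\leq\b\}.
\]
They satisfy
\begin{equation}\label{inclusions}
\cK_0(\b)\subset\cK_\d(\b)\subset\Gamma(\b)\subset\{A\geq\cot\b\,\a\}\subset\cU.
\end{equation}
The next two lemmas are of a well-known type; compare \cite{Che21,Mur26} and \cite[Section 2]{Liu26}.

\begin{lem}\label{sub}
Let $\cK$ be admissible and let $u$ be a $\cK$-subsolution.
\begin{enumerate}
\item Write $F_u=\dd U$ in a chart, let $U_r\searrow U$ be the usual convolutions, and let $\tau>1$. On each relatively compact subset, $\tau\dd U_r\in\cK$ for small $r$.
\item If $q$ is smooth and $u-q$ has a local maximum at $x$, then $F_q(x)\in\cK$.
\item Let $W_j$ be smooth PSH functions in a chart that converge in $L^1_\loc$ to a PSH function $W$. If $\dd W_j\in\cK$, then $(\dd W)_\ac\in\cK$ a.e. If $\dd W_j\in\cU$ and $(G_\d(\dd W_j)-\b)_+\to0$ in $L^1_\loc$, then $G_\d((\dd W)_\ac)\leq\b$ a.e.
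\item The maximum of two $\cK$-subsolutions is a $\cK$-subsolution.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For small $r$ we have $\a(x)\leq\tau\a(y)$ whenever $|x-y|\leq r$. The eigenvalues of $\tau(F_u)_\ac(y)$ relative to $\a(x)$ then dominate those of $(F_u)_\ac(y)$ relative to $\a(y)$. Average in $y$ and use the convexity of $\cK$. The singular part of $F_u$ adds a semipositive form.

(2) Write $F_q=\dd Q$ near $x$, with $U-Q=u-q$. For $\e>0$, the functions $U_r-Q-\e|z-x|^2$ decrease to an upper semicontinuous function with a strict local maximum at $x$. So they have local maxima at points $x_r\to x$. By (1), $\tau\dd(Q+\e|z-x|^2)\in\cK$ at $x_r$. Let $r\to0$, and then $\e\to0$ and $\tau\to1$.

(3) In a smooth unitary frame, $\dd W_j\to\dd W$ as matrix-valued measures. If $\ell$ is an affine function and $\ell(\dd W_j)_+\to0$ in $L^1_\loc$, then $\ell(\dd W)$ is a nonpositive measure, so $\ell((\dd W)_\ac)\leq0$ a.e. It remains to note that $\cK$ is a countable intersection of half-spaces, and that $G_\d|_\cU$ is a countable supremum of affine functions.

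(4) The complex Hessian of a regularized maximum of two smooth functions dominates a convex combination of their complex Hessians. Apply this to the approximations in (1), pass to the limit by (3), and let $\tau\to1$.
\end{proof}

\subsection{Non-pluripolar masses}
Let $\Pi$ be a function of the form $\Pi(A)\a^n=\sum_pc_pA^p\wedge\a^{n-p}$ with $c_p\in\R$, for example $1$, $\det$ or $H_\b$. For a closed positive $(1,1)$-current $T$ on $X$, we define the finite signed measure $\langle\Pi(T)\rangle:=\sum_pc_p\langle T^p\wedge\a^{n-p}\rangle$. Non-pluripolar products are local in the plurifine topology and do not charge pluripolar sets \cite{BEGZ10}. We also use the monotonicity theorem of \cite{WN19} and \cite[Theorem 1.1]{DDL18}: for $\hat F$-PSH functions $u,w$ and $0\leq p\leq n$,
\begin{equation}\label{WN}
u\leq w+C\quad\Longrightarrow\quad\int_X\langle F_u^p\wedge\a^{n-p}\rangle\leq\int_X\langle F_w^p\wedge\a^{n-p}\rangle.
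\end{equation}

\begin{lem}\label{transfer}
\begin{enumerate}
\item Suppose that $T=\dd U$ in a chart, and that $U$ is a decreasing limit of smooth PSH functions $U_j$ with $\Pi(\dd U_j)\geq0$. Then $\langle\Pi(T)\rangle\geq(\liminf_j\Pi(\dd U_j))\,\a^n$ in that chart.
\item If $\Pi\geq0$ on an admissible set $\cK$ and $u$ is a $\cK$-subsolution, then $\langle\Pi(F_u)\rangle\geq\Pi((F_u)_\ac)\,\a^n\geq0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The function $\chi_k:=\max(U,-k)-\max(U,1-k)+1$ is a difference of locally bounded PSH functions. It is nonnegative, vanishes outside $\{U>-k\}$, and increases to $1$ on $\{U>-\infty\}$ as $k\to\infty$. Since $\{U>-k\}$ lies in the open set $\{U_j>-k\}$, the Bedford--Taylor convergence theorem \cite{BT82} gives
\[
\chi_k\Pi(\dd U_j)\a^n=\chi_k\big\langle\Pi(\dd\max(U_j,-k))\big\rangle\longrightarrow\chi_k\langle\Pi(T)\rangle
\]
weakly as $j\to\infty$. Apply Fatou's lemma and let $k\to\infty$.

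(2) We have $\dd U_r\to(F_u)_\ac$ a.e. By (1) and Lemma \ref{sub} (1), $\langle\Pi(\tau F_u)\rangle\geq\Pi(\tau(F_u)_\ac)\a^n$ for every $\tau>1$. Let $\tau\to1$ and use Fatou's lemma again.
\end{proof}

The coefficients of $H_\b$ have mixed signs. Nevertheless, the truncation argument of \cite{WN19,DDL18} extends \eqref{WN} to $H_\b$ on the class of $\Gamma(\b)$-subsolutions.

\begin{lem}\label{monotone}
Let $0<\b<\theta_0$, and let $u,w$ be $\Gamma(\b)$-subsolutions with $u\leq w+C$. Then $\int_X\langle H_\b(F_u)\rangle\leq\int_X\langle H_\b(F_w)\rangle$.
\end{lem}
\begin{proof}
On $\Gamma(\b)$ we have $\theta\leq\b+1/\lambda_1$, so $H_\b\geq-v/\lambda_1$. By \eqref{onU}, for each $\e>0$ there is $C_\e$ such that $H_\b+\e\det+C_\e\geq0$ on $\Gamma(\b)$.

The function $w_j:=\max(u,w-j)$ is a $\Gamma(\b)$-subsolution, and $w_j-w$ is bounded. By \eqref{WN}, $\langle H_\b(F_{w_j})\rangle$ and $\langle H_\b(F_w)\rangle$ have the same integral. We use plurifine locality on $E_j:=\{u>w-j\}$ and Lemma \ref{transfer} (2) on its complement to get
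\[
\int_X\langle H_\b(F_w)\rangle\geq\int_{E_j}\langle H_\b(F_u)\rangle-\e[\hat F]^n-C_\e\int_{X\setminus E_j}\a^n.
\]
The sets $E_j$ increase to $\{u>-\infty\}$. Let $j\to\infty$ and then $\e\to0$.
\end{proof}

%==============Section 3==========================
\section{Long time existence}\label{longtime}
Besides \eqref{LBMCF}, we need two auxiliary flows. The following extension of the existence theorem in \cite{JY17,Tak21} covers all three.

\begin{thm}\label{exist}
Let $G=G_\d$ and $\e\geq0$, and let $\rho(t,s)$ be smooth on $[0,\infty)\times\R$ with $\rho_s>0$ and $\rho_{ss}\geq0$. Let $w_0$ be smooth with $F_{w_0}\in\cU$ and $G(F_{w_0})<\theta_0$. Then
\begin{equation}\label{general}
\p_tw=-\rho(t,G(F_w))-\e w
\end{equation}
has a smooth solution on $X\times[0,\infty)$ starting from $w_0$, with $F_w\in\cU$ and
\[
G(F_w)\leq\theta_1:=\max\big\{\max_XG(F_{w_0}),\ \max_XG(\hat F)\big\}<\theta_0.
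\]
If $\e=0$, then $\min_XG(F_{w_t})$ is nondecreasing.
\end{thm}
\begin{proof}
By \eqref{inclusions}, $F_{w_0}$ lies in the interior of $\cU$, where the equation is parabolic. Consider the maximal solution with $F=F_w$ in the interior of $\cU$. Put $Lf:=-DG(\dd f)$, with $DG$ evaluated at $F$. By convexity,
\[
\p_tG=L\big(\rho(t,G)\big)+\e\,DG(\hat F-F)\leq L\big(\rho(t,G)\big)+\e\big(G(\hat F)-G\big),
\]
with equality if $\e=0$. The maximum principle gives both assertions on $G$. In particular $F\geq\cot\theta_1\,\a$, so $F$ stays away from $\p\cU$.

Let $\nabla$ be the connection of $\a$, and compute in normal coordinates. Since $F$ is closed, $\sum_k\nabla_{\bar k}\nabla_kF_{i\bar j}-\p_i\p_{\bar j}\sigma$ is a contraction of $F$ with the curvature of $\a$. The eigenvalues of the coefficient matrix of $L$ lie in $(0,1]$. Taking the Laplacian of \eqref{general} and using $\rho_{ss}\geq0$, we obtain
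\begin{equation}\label{trace}
\p_t\sigma\leq\rho_s\,(L\sigma+C_0\sigma-\cQ)+\e\sigma(\hat F),\qquad
\cQ:=\sum_kD^2G(\nabla_kF,\nabla_{\bar k}F)\geq0,
\end{equation}
where $C_0>0$ depends only on $(X,\a)$. On a finite time interval, $\rho_s$ lies between two positive constants because $0<G\leq\theta_1$. Hence $\sigma$, $w$ and $\p_tw$ are bounded there.

The equation is then concave and uniformly parabolic on a compact convex set of matrices containing the values of $F$. For such equations in the complex Hessian, the Evans--Krylov theorem gives interior parabolic $C^{2,\g}$ estimates \cite{Kry82,Wan12,Chu16}. Schauder theory bounds all higher derivatives, so the solution continues past any finite time.
\end{proof}

Now let $\phi_t$ be the LBMCF with $\phi_0\in\HC$. Theorem \ref{exist} applies with $\d=\e=0$ and $\rho=s-\hat\theta$, after enlarging $\theta_0$ for this purpose only. Thus $\phi_t\in\HC$ for all $t$, $|\p_t\phi|<\frac\pi2$, and $F_{\phi_t}\geq c\a$ for a constant $c>0$ depending on $\phi_0$. We set
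\[
S:=\sigma(F_{\phi_t})+1+\frac nc.
\]

\begin{lem}\label{logS}
We have $(\p_t-\Delta_\eta)\log S\leq C_0$, where $C_0$ depends only on $(X,\a)$.
\end{lem}
\begin{proof}
Diagonalize $F$ at a point. Since $\p_i\sigma=\sum_j\nabla_jF_{i\bar j}$, the Cauchy--Schwarz inequality and \eqref{hessian} give
\[
|\p S|_\eta^2\leq\Big(\sum_j\frac{1+\lambda_j^2}{\lambda_j}\Big)\sum_{i,j}\frac{\lambda_j|\nabla_jF_{i\bar j}|^2}{(1+\lambda_i^2)(1+\lambda_j^2)}\leq S\cQ.
\]
By \eqref{trace}, $(\p_t-\Delta_\eta)\log S\leq C_0-\cQ/S+|\p S|^2_\eta/S^2\leq C_0$.
\end{proof}

\begin{lem}\label{compare}
\begin{enumerate}
\item If $u$ is a $\cK_0(\b)$-subsolution, then $\min_X(\phi_t-u)-(\hat\theta-\b)t$ is nondecreasing.
\item If $f\in\HC$ and $\theta(F_f)\geq\b$, then $\max_X(\phi_t-f)-(\hat\theta-\b)t$ is nonincreasing.
\end{enumerate}
\end{lem}
\begin{proof}
For $\e>0$, the lower semicontinuous function $\phi_t-u-(\hat\theta-\b-\e)t$ attains its minimum on $X\times[t_1,t_2]$. At a minimum point, Lemma \ref{sub} (2) gives $\theta(F_{\phi_t})\leq\b$, so its time derivative is at least $\e$. Hence the minimum is attained at time $t_1$. Letting $\e\to0$ proves (1). Part (2) is the classical maximum principle.
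\end{proof}

%==============Section 4==========================
\section{Construction of a strict subsolution}\label{barrier}
\subsection{A min-max formula}
For $0\leq\d\leq\d_0$, define
\[
\b_\d:=\inf\{\b\in(0,\theta_0)\mid\text{a }\cK_\d(\b)\text{-subsolution exists}\}\leq\max_X\theta(\hat F).
\]

\begin{prop}\label{minmax}
We have $\b_\d>0$, and a $\cK_\d(\b_\d)$-subsolution exists. For every $\e>0$ there is a smooth $f$ with $F_f\in\cU$ and $\b_\d-\e\leq G_\d(F_f)<\theta_0$. Moreover $\b_0=\theta_*$.
\end{prop}
\begin{proof}
Write $G=G_\d$, and solve $\p_tw=-G(F_w)-\e w$ with $w_0=0$. The function $\p_tw$ satisfies $(\p_t-L+\e)\p_tw=0$, so $|\p_tw|\leq\theta_0e^{-\e t}$. Choose $t$ so large that $|\p_tw|\leq\e$, and put $f_\e:=w_t-\sup_Xw_t$ and $b_\e:=-\e\sup_Xw_t$. Then
\begin{equation}\label{discount}
b_\e-\e\leq G(F_{f_\e})\leq b_\e+\e+\e|f_\e|,\qquad0<G(F_{f_\e})\leq\max_X\theta(\hat F).
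\end{equation}
Evaluating at a maximum point of $f_\e$ gives $-\e\leq b_\e\leq\max_X\theta(\hat F)+\e$. Along a sequence $\e\to0$ we therefore have $b_\e\to b<\theta_0$ and $f_\e\to u$ in $L^1$. By \eqref{discount} and Lemma \ref{sub} (3), $(F_u)_\ac\in\cU$ and $0<G((F_u)_\ac)\leq b$ a.e. So $b>0$ and $u$ is a $\cK_\d(b)$-subsolution.

Conversely, let $u'$ be a $\cK_\d(\b)$-subsolution and let $f$ be smooth. By Lemma \ref{sub} (2), $F_f\in\cK_\d(\b)$ at a maximum point of $u'-f$. Taking $f=f_\e$ gives $b\leq\b$. Thus $b=\b_\d$, and the functions $f_\e$ along our sequence prove the second assertion. For $\d=0$, taking an arbitrary $f\in\HC$ gives $\theta_*\leq\b_0$, while $f_\e\in\HC$ gives $\theta_*\geq\b_0$.
\end{proof}

\subsection{The mass inequality}
The following is the key step. It is modeled on the use of PSH envelopes to prove Morse inequalities \cite{BD12}. In place of an envelope we take the limit of a decreasing flow with an exponential penalty, in the spirit of \cite{Ber19}.

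\begin{prop}\label{morse}
There is $c_1=c_1(n,\theta_0)>0$ such that, for $0\leq\d\leq\d_0$, every $\cK_\d(\b_\d)$-subsolution $u$ satisfies
\[
\int_X\langle H_{\b_\d}(F_u)\rangle\leq-c_1\d\,[\a]^n.
\]
\end{prop}
\begin{proof}
Write $G=G_\d$ and $\b=\b_\d$, and fix $0<\e<\min(\b,\theta_0-\b)$. Take $f$ as in Proposition \ref{minmax}, and solve
\[
\p_tw=-\exp\big((1+t)(G(F_w)-\b-\e)\big),\qquad w_0=f.
\]
By Theorem \ref{exist}, the solution exists for all time and satisfies
\begin{equation}\label{pinch}
F_{w_t}\in\cU,\qquad\b-\e\leq G(F_{w_t})<\theta_0.
\end{equation}

We first show that $w_t$ has a limit. Consider a maximum point of
\[
u-w_t-2\int_0^te^{-(1+s)\e}\,ds
\]
on $X\times[0,T]$. There $G(F_{w_t})\leq\b$ by Lemma \ref{sub} (2), so $-\p_tw\leq e^{-(1+t)\e}$ and the displayed function has negative time derivative. Hence the maximum is attained at $t=0$, and $w_t\geq u-C_\e$ for all $t$. It follows that $w_t$ decreases to an $\hat F$-PSH function $w_\infty\geq u-C_\e$. Moreover,
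\[
\int_0^\infty\!\!\int_X(G(F_{w_t})-\b-\e)_+\,\a^n\,dt\leq\int_0^\infty\!\!\int_X(-\p_tw)\,\a^n\,dt=\int_X(f-w_\infty)\,\a^n<\infty.
\]
Applying Lemma \ref{sub} (3) along a suitable sequence of times, we see that $w_\infty$ is a $\cK_\d(\b+\e)$-subsolution. Both $u$ and $w_\infty$ are thus $\Gamma(\b+\e)$-subsolutions, and Lemma \ref{monotone} gives
\begin{equation}\label{massuw}
\int_X\langle H_{\b+\e}(F_u)\rangle\leq\int_X\langle H_{\b+\e}(F_{w_\infty})\rangle.
\end{equation}

Next we bound the right hand side. Put $y:=\theta(F_{w_t})-\b+\e$. By \eqref{pinch} and $\theta\leq2P\leq2G$, we have $\d/\sigma\leq y\leq2\theta_0<\pi$. Hence $\sin y\geq\frac{\sin2\theta_0}{2\theta_0}\cdot\frac\d\sigma$. Using $v\geq\sigma/n$ and \eqref{onU}, we get
\[
H_{\b+\e}(F_{w_t})=v\sin(2\e-y)\leq2\e v-v\sin y\leq C\e\det F_{w_t}-c_1\d,
\]
where $c_1:=\frac{\sin2\theta_0}{2n\theta_0}$ and $C:=2\cos^{-n}\theta_0$. Since $w_t$ is decreasing, Lemma \ref{transfer} (1) applies to $\Pi=C\e\det-c_1\d-H_{\b+\e}$, and yields
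\[
\int_X\langle H_{\b+\e}(F_{w_\infty})\rangle\leq C\e[\hat F]^n-c_1\d[\a]^n.
\]
Combine this with \eqref{massuw} and let $\e\to0$.
\end{proof}

\begin{thm}\label{gap}
\begin{enumerate}
\item Every $\cK_0(\theta_*)$-subsolution $u$ satisfies $\langle H_{\theta_*}(F_u)\rangle=0$, and $\theta((F_u)_\ac)=\theta_*$ almost everywhere.
\item There are $\g\in(0,\theta_*)$ and a $\Gamma(\g)$-subsolution $\psi\leq0$.
\end{enumerate}
\end{thm}
\begin{proof}
On $\cK_0(\theta_*)$ we have $H_{\theta_*}\geq0$, with equality only where $\theta=\theta_*$. By Lemma \ref{transfer} (2),
\[
\langle H_{\theta_*}(F_u)\rangle\geq H_{\theta_*}((F_u)_\ac)\,\a^n\geq0.
\]
The left hand side has nonpositive integral by Proposition \ref{morse} with $\d=0$. This proves (1).

Such a $u$ exists by Proposition \ref{minmax}, and it is also a $\cK_{\d_0}(\theta_*)$-subsolution. So $\b_{\d_0}\leq\theta_*$. If equality held, Proposition \ref{morse} with $\d=\d_0$ would contradict (1). Hence $\g:=\b_{\d_0}<\theta_*$, and we may take for $\psi$ any nonpositive $\cK_{\d_0}(\g)$-subsolution.
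\end{proof}

%==============Section 5==========================
\section{Convergence of the flow}\label{convergence}
Let $\phi_t$ be the LBMCF with $\phi_0\in\HC$. In the first two subsections, $\psi\leq0$ is an arbitrary $\Gamma(\g)$-subsolution with $\g<\theta_*$. We set
\[
\kappa:=\frac{\theta_*-\g}3,\qquad\Lambda:=\frac{C_0}\kappa.
\]
These two numbers do not depend on $\phi_0$. Constants denoted by $C$ may depend on $\phi_0$, $\psi$ and $\g$, but not on time.

\subsection{$C^0$-estimate and estimate for the eigenvalues}
The second order estimate below is a variant of those in \cite{SW08,Sze18,PT17,Tak21}. We derive the $C^0$-estimate from it.

\begin{lem}\label{weighted}
For all $t\geq0$ we have $\phi_t-\sup_X\phi_t\geq\psi-C$ and $S\leq Ce^{-\Lambda\psi}$.
\end{lem}
\begin{proof}
We begin by normalizing the flow. Choose $f\in\HC$ with $\theta(F_f)\geq\theta_*-\kappa$, and put
\[
m(t):=\int_t^{t+1}\max_X(\phi_s-f)\,ds,\qquad\varphi_t:=\phi_t-m(t).
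\]
The function $m$ is $C^1$, and $m'\leq\hat\theta-\theta_*+\kappa$ by Lemma \ref{compare} (2). Since $|\p_t\phi|<\frac\pi2$, we obtain
\begin{equation}\label{normalized}
|\sup_X\varphi_t|\leq C,\qquad\|\varphi_t\|_{L^1}\leq C,\qquad\p_t\varphi\geq\g+2\kappa-\theta(F_{\phi_t}).
\end{equation}

Fix $T>0$ and put $q:=\varphi-\Lambda^{-1}\log S$. The upper semicontinuous function $\psi-q$ attains its maximum on $X\times[0,T]$ at some $(\hat x,\hat t)$. We claim that $S(\hat x,\hat t)\leq C$. This is clear if $\hat t=0$. Otherwise, at this point $\p_tq\leq0$, and $B:=F_q\in\Gamma(\g)$ by Lemma \ref{sub} (2). In a unitary frame diagonalizing $F_\phi$, Lemma \ref{logS} and \eqref{normalized} give
\begin{equation}\label{atmax}
0\geq\p_t\varphi+\Delta_\eta(q-\varphi)-\kappa
\geq\g+\kappa+\sum_{i=1}^n\Big(\frac{B_{i\bar i}-\lambda_i}{1+\lambda_i^2}-\arccot\lambda_i\Big).
\end{equation}
The term with $i=1$ is at least $-2/\lambda_1$. By convexity of $\arccot$ on $[0,\infty)$, the remaining terms add up to at least $-\sum_{i\geq2}\arccot B_{i\bar i}$. The diagonal part of $B$ is an average of unitary conjugates of $B$, so it lies in $\Gamma(\g)$. Hence $\sum_{i\geq2}\arccot B_{i\bar i}\leq\g$. Now \eqref{atmax} gives $\lambda_1\leq2/\kappa$, which proves the claim.

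Let $I:=\min_{X\times[0,T]}(\varphi-\psi)$, attained at $(x_0,t_0)$. The claim implies that
\begin{equation}\label{Sbound}
S\,e^{\Lambda(\psi-\varphi+I)}\leq C\quad\text{on }X\times[0,T].
\end{equation}
It remains to bound $I$ from below. Consider $g:=e^{\Lambda(\psi-\varphi_{t_0}+I)}$, which satisfies $0\leq g\leq1=g(x_0)$. Since $\dd(\psi-\varphi_{t_0})\geq-F_{\phi_{t_0}}$, the estimate \eqref{Sbound} gives
\[
\dd g\geq-\Lambda gF_{\phi_{t_0}}\geq-C\a
\]
in the sense of currents. Thus $g$ is $C\a$-PSH. The sub-mean value inequality on a coordinate ball of radius $r$ about $x_0$ gives $1\leq Cr^{-2n}\int_Xg\,\a^n+Cr^2$. Choosing a small fixed $r$, we get a uniform positive lower bound for $\int_Xg\,\a^n$. As $g\leq1$, there is a uniform $c_2>0$ such that $\{g\geq c_2\}$ has volume at least $c_2$. On this set, $\varphi_{t_0}\leq\varphi_{t_0}-\psi\leq I+C$. The $L^1$ bound in \eqref{normalized} now forces $I\geq-C$, independently of $T$. Together with \eqref{normalized} and \eqref{Sbound}, this proves both estimates.
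\end{proof}

\subsection{Higher order estimates}
The function $\psi$ need not be locally bounded anywhere. However, the set
\[
Y_\psi:=\{x\in X\mid e^{-(6n+1)\Lambda\psi}\text{ is not integrable on any neighborhood of }x\}
\]
is the zero set of a multiplier ideal sheaf. It is therefore analytic \cite{Nad90}, and it is proper by Skoda's integrability theorem. We pass from integral to pointwise bounds, as is done for the complex Monge--Amp\`ere equation in \cite{BlD11}.

\begin{thm}\label{local}
For every compact $K\subset X\setminus Y_\psi$ and every $k\geq0$, there is $C=C(k,K)$ such that $\|\phi_t-\sup_X\phi_t\|_{C^k(K)}\leq C$ for all $t\geq0$.
\end{thm}
\begin{proof}
We use Krylov's maximum principle (\cite{Kry76}, see also \cite[Chapter VII]{Lie96}). Let $D$ be the product of a ball in $\R^d$ and a time interval of length one. If $h$ is smooth on $\overline D$, vanishes on the parabolic boundary, and satisfies $\p_th-a^{kl}h_{kl}\leq b$ with $(a^{kl})>0$ and $b\geq0$, then
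\[
\sup_Dh\leq C\Big(\int_D\frac{b^{d+1}}{\det(a^{kl})}\Big)^{1/(d+1)},
\]
where $C$ depends only on $d$ and the radius of the ball.

Take coordinate balls $V'\Subset V\Subset X\setminus Y_\psi$, and let $D=V\times[t,t+1]$. Let $\zeta$ be a time translate of a fixed cutoff function that vanishes on the parabolic boundary of $D$ and equals $1$ on $V'\times[t+\frac12,t+1]$. Lemma \ref{logS} says that $(\p_t-\Delta_\eta)S\leq C_0S-|\p S|_\eta^2/S$. Since $\eta\geq\a$, we get
\[
(\p_t-\Delta_\eta)(\zeta^2S)\leq CS+4\zeta|\p\zeta|_\eta|\p S|_\eta-\zeta^2\frac{|\p S|^2_\eta}S\leq C'S.
\]
In real coordinates $\Delta_\eta$ has no first order terms, and its coefficient matrix has eigenvalues at least $C^{-1}S^{-2}$. With $d=2n$, Lemma \ref{weighted} therefore gives
\[
\big(\sup_D\zeta^2S\big)^{2n+1}\leq C\int_DS^{2n+1}S^{4n}\leq C\int_Ve^{-(6n+1)\Lambda\psi}\a^n<\infty.
\]
So $F_{\phi_t}$ is uniformly equivalent to $\a$ on compact subsets of $X\setminus Y_\psi$. The functions $\phi_t-\sup_X\phi_t$ are bounded in $L^1$ and have locally bounded Laplacians there, so they are locally uniformly bounded. We conclude by applying the interior Evans--Krylov and Schauder estimates to $\phi_{t+s}-\sup_X\phi_t$ for $s\in[0,1]$.
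\end{proof}

\subsection{Completion of the proof of Theorem \ref{main}}
Fix $\psi$ and $\g$ as in Theorem \ref{gap} (2), and put $Y:=Y_\psi$. This set does not depend on $\phi_0$.

\begin{proof}[Proof of (1) and (2)]
An $\hat F$-PSH function satisfies $\Theta_\a\geq\Theta_*$ a.e.\ exactly when it is a $\cK_0(\theta_*)$-subsolution. Let $u$ be any such function with $\sup_Xu=0$; one exists by Proposition \ref{minmax}. Let $t_j\to\infty$ be any sequence. By Theorem \ref{local}, after passing to a subsequence, $\phi_{t_j+t}-\sup_X\phi_{t_j}$ converges smoothly on compact subsets of $(X\setminus Y)\times[0,\infty)$ to a solution $\Phi_t$ of \eqref{LBMCF}. We may also assume that $\phi_{t_j}-\sup_X\phi_{t_j}$ converges in $L^1(X)$ to an $\hat F$-PSH function $u_\infty$. Then $\sup_Xu_\infty=0$ and $u_\infty=\Phi_0$ on $X\setminus Y$. We show in three steps that $u_\infty=u$.

{\it Step 1: the limit has constant phase.} By \cite[Proposition 3.4]{JY17},
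\[
\frac d{dt}\int_Xv\,\a^n=-\int_X|\p\theta|_\eta^2\,v\,\a^n
\]
along the flow. The right hand side is thus integrable over $[0,\infty)$, and so $d\theta(F_{\Phi_t})=0$ for all $t$. Since $X\setminus Y$ is connected, $\p_t\Phi_t$ is constant in space, and $F_{\Phi_t}$ is independent of $t$. Hence there is a constant $\b$ with
\[
\theta(F_{u_\infty})=\b,\qquad\Phi_t=u_\infty+(\hat\theta-\b)t\qquad\text{on }X\setminus Y.
\]

{\it Step 2: $\b\leq\theta_*$.} For small $s>0$ put $\psi_s:=(1-s)u+s\psi$. By convexity, $\psi_s$ is a $\Gamma((1-s)\theta_*+s\g)$-subsolution and also a $\cK_0(\theta_*+s\pi)$-subsolution. The first property allows us to apply Lemma \ref{weighted} to $\psi_s$, so $\phi_{t_j}-\sup_X\phi_{t_j}\geq\psi_s-C_s$. The second property and Lemma \ref{compare} (1) then give
\begin{equation}\label{lower}
u_\infty+(\hat\theta-\b)t\geq\psi_s-C_s+(\hat\theta-\theta_*-s\pi)t,\qquad t\geq0.
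\end{equation}
Letting $t\to\infty$ and then $s\to0$, we find $\b\leq\theta_*$. Thus $u_\infty$ is a $\cK_0(\theta_*)$-subsolution.

{\it Step 3: $u_\infty=u$.} Theorem \ref{gap} (1) applies to $u$, $u_\infty$ and $\frac12(u+u_\infty)$, so all three have $\theta=\theta_*$ a.e. By strict convexity of $\theta$, we have $(F_u)_\ac=(F_{u_\infty})_\ac$. Let $D_1,\dots,D_l$ be the components of $Y$ of codimension one, and let $\nu(\cdot,D_i)$ denote generic Lelong numbers. As $u_\infty$ is smooth outside $Y$, the support theorem for closed positive currents and Siu's decomposition \cite[Chapter III]{Dem} give
\[
F_{u_\infty}=(F_{u_\infty})_\ac+\sum_i\nu(F_{u_\infty},D_i)[D_i],\qquad
F_u\geq(F_u)_\ac+\sum_i\nu(F_u,D_i)[D_i].
\]
By \eqref{lower} at $t=0$, we have $\nu(F_{u_\infty},D_i)\leq(1-s)\nu(F_u,D_i)+s\nu(F_\psi,D_i)$ for all small $s>0$. Therefore $F_u\geq F_{u_\infty}$. These currents are cohomologous, so they are equal, and $u=u_\infty$ by the normalization.

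Since $u$ and the sequence $t_j$ were chosen independently and arbitrarily, $u=:u_*$ is unique and the whole flow converges as claimed. By \eqref{inclusions}, $F_{u_*}\geq\cot\theta_*\,\a$. Theorem \ref{gap} (1) gives \eqref{weakeq}, as well as $\Theta_\a(u_*)=\Theta_*$ on $X\setminus Y$.
\end{proof}

\begin{proof}[Proof of (3)]
If $u_*$ is bounded, its Bedford--Taylor products do not charge $Y$, and their masses are the cohomological ones. So \eqref{weakeq} and \eqref{Hbeta} give $\theta_*=\hat\theta$. Let $\mu$ be the measure $v(F_{u_*})\a^n$ on $X\setminus Y$. By \eqref{onU}, $\mu\leq CF_{u_*}^n$. At $F_{u_*}$ we have $DH_{\theta_*}=-vD\theta$. Hence the convexity of $\theta$ gives, on $X\setminus Y$,
\[
(\p_t\phi)\,\mu=(\theta_*-\theta(F_{\phi_t}))\,\mu\leq n\,\Im\big(e^{\ii\theta_*}(F_{u_*}-\ii\a)^{n-1}\big)\wedge(F_{\phi_t}-F_{u_*}).
\]
The right hand side has integral zero, so $\int\phi_t\,d\mu$ is nonincreasing. The Chern--Levine--Nirenberg inequality gives $\int(\phi_t-\sup_X\phi_t)\,d\mu\geq-C$, and therefore $\sup_X\phi_t\leq C$. Also $\phi_t\geq u_*-C$ by Lemma \ref{compare} (1). Thus $\phi_t$ is uniformly bounded and $\int\phi_t\,d\mu$ converges. By (2) and dominated convergence, $\int(\phi_t-\sup_X\phi_t)\,d\mu$ converges too. Hence so does $\sup_X\phi_t$.
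\end{proof}

The proof works with $Y=Y_\psi$ for any $\Gamma(\g)$-subsolution $\psi\leq0$ with $\g<\theta_*$. In particular, the convergence is smooth on every open set where some such $\psi$ is locally bounded.

%==============Section 6==========================
\section{Applications and an example}\label{applications}
\subsection{The phase of the limit}
\begin{proof}[Proof of Theorem \ref{semistable}]
Condition (c) says that a smooth $\Gamma(\hat\theta+\e)$-subsolution exists for every small $\e>0$. So (b) implies (c).

Assume (c). We compare $u_*$ with such a subsolution. Lemma \ref{transfer} (2), Lemma \ref{monotone} and \eqref{Hbeta} give
\[
\sin(\hat\theta+\e-\theta_*)\,[\a]^n\leq\int_X\langle H_{\hat\theta+\e}(F_{u_*})\rangle\leq|Z|\sin\e.
\]
Letting $\e\to0$ gives (a).

Assume (a), and let $\phi_t$ be the LBMCF with $\phi_0=0$. By convexity, the average $\bar\phi_T:=\frac1T\int_0^T\phi_t\,dt$ lies in $\HC$ and satisfies $\theta(F_{\bar\phi_T})\leq\hat\theta-\phi_T/T$. Lemma \ref{compare} (1) gives $\phi_t\geq u_*$, so $\sup_X\phi_t\geq0$. To prove (b), it therefore suffices to show that $\varphi_t:=\phi_t-\sup_X\phi_t$ satisfies $\min_X\varphi_t=o(t)$.

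We first prove that
\begin{equation}\label{energy}
\int_X(-\varphi_t)F_{\phi_t}^n=o(t).
\end{equation}
Given $\e>0$, let $f_t$ be the LBMCF starting from some $f_0\in\HC$ with $\theta(F_{f_0})\geq\hat\theta-\e$. Then $\p_tf\leq\e$ by Theorem \ref{exist}, and $|f_t-\phi_t|\leq C_\e$ by the maximum principle. By \eqref{Hbeta}, $\int_Xv\sin(\p_tf)\,\a^n=0$, where $v=v(F_{f_t})$. Since $|\p_tf|<\frac\pi2$ and $F_{f_t}^n\leq v\a^n\leq(\a+F_{f_t})^n$, the negative part of $\p_tf$ satisfies
\[
\int_X(\p_tf)_-F_{f_t}^n\leq\frac\pi2\int_X(\sin\p_tf)_+\,v\,\a^n\leq C\e,
\]
with $C$ independent of $\e$. The Monge--Amp\`ere energy $\mathcal E(f):=\frac1{n+1}\sum_{j=0}^n\int_XfF_f^j\wedge\hat F^{n-j}$ has differential $F_f^n$ and is monotone on $\hat F$-PSH functions. Hence $\mathcal E(f_t)\geq-C\e t-C_\e$. Since $\varphi_t\geq f_t-\e t-C_\e$, a bound of the same form holds for $\mathcal E(\varphi_t)$. As $\int_X(-\varphi_t)F_{\phi_t}^n\leq-(n+1)\mathcal E(\varphi_t)$, this proves \eqref{energy}.

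Now suppose that $\varphi_t(x_t)\leq-4at$ for some $a>0$ and points $x_t$, along a sequence $t\to\infty$. Lemma \ref{logS} gives $S\leq Ce^{C_0t}$, so $|\nabla\varphi_t|\leq Ce^{C_0t}$ by Green's formula. Take coordinates $z$ on a unit ball centered at $x_t$, translated from a fixed finite atlas, and put $r:=e^{-C_0t}$. For large $t$ we have $\varphi_t\leq-3at$ on $\{|z|<r\}$. Let
\[
g:=b\,\chi(z)\log(|z|^2+r^2),
\]
where $\chi$ is a fixed cutoff function supported in $\{|z|<\frac12\}$ and equal to $1$ near $0$. We choose $b>0$, independent of $t$, so small that $F_g\geq0$ and $2bC_0<a$. Then $-at<g\leq0$, and so
\[
\{|z|<r\}\subset\{\varphi_t<g-2at\}\subset\{\varphi_t<-2at\}.
\]
By the comparison principle and scaling,
\[
\int_{\{\varphi_t<-2at\}}F_{\phi_t}^n\geq\int_{\{|z|<r\}}F_g^n\geq b^n\int_{\{|z|<1\}}\big(\dd\log(|z|^2+1)\big)^n>0.
\]
The last quantity does not depend on $t$. This contradicts \eqref{energy}, and (b) follows.
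\end{proof}

\subsection{The case $n=2$}
We need three facts about a big class on a K\"ahler surface. First, it has a Zariski decomposition $\cP+\{N\}$, where $\cP$ is nef and big, $\cP^2$ is the volume of the class, and $\cP\cdot C=0$ for each component $C$ of $N$ \cite{Bou04}. Second, $\cP$ contains a positive current $R$ with minimal singularities, smooth on a Zariski open set, such that $\langle R^2\rangle=(\cP^2/[\a]^2)\,\a^2$ \cite{BEGZ10}. Third, the union of the curves $C$ with $\cP\cdot C=0$ is a proper analytic subset, and $\cP$ contains a K\"ahler current that is smooth outside it \cite{Bou04,CT15}. The current $T_s$ below is the one constructed in \cite{DMS23}.

\begin{proof}[Proof of Corollary \ref{surface}]
We have $\xi=\cot\theta_*>0$ and $F_{u_*}\geq\xi\a$. Equation \eqref{weakeq} reads $\langle(F_{u_*}-\xi\a)^2\rangle=(1+\xi^2)\a^2$. The volume of a class bounds the non-pluripolar mass of its positive currents \cite{BEGZ10}, so $s=\xi$ satisfies
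\begin{equation}\label{volume}
\vol([\hat F]-s[\a])\geq(1+s^2)[\a]^2.
\end{equation}
Let $s\geq\xi$ be any solution of \eqref{volume}. Write $[\hat F]-s[\a]=\cP_s+\{N_s\}$, take $R_s\in\cP_s$ as above, and put $T_s:=s\a+R_s+[N_s]\in[\hat F]$. Almost everywhere, its eigenvalues satisfy $\lambda_i>s$ and
\[
(\lambda_1-s)(\lambda_2-s)=\frac{\cP_s^2}{[\a]^2}\geq1+s^2,
\]
so that $\cot\theta=\frac{\lambda_1\lambda_2-1}{\lambda_1+\lambda_2}\geq s\geq\xi$. By Theorem \ref{main}, $T_s=F_{u_*}$ and $\cot\theta=\xi$. Thus $s=\xi$, and equality holds in \eqref{volume}. This proves the formula for $\xi$ and (2).

For (1), let $R'\in\cP$ be the K\"ahler current in the third fact, and define $\psi\leq0$ by $F_\psi=\xi\a+R'+[N]$. Then $F_\psi\geq(\xi+\e)\a$ for some $\e>0$, so $\psi$ is a $\Gamma(\g)$-subsolution with $\g=\arccot(\xi+\e)<\theta_*$. It is smooth outside the finitely many curves with $\cP\cdot C=0$, so their union contains $Y_\psi$. They satisfy $C^2<0$ by the Hodge index theorem.

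For (3), condition (c) of Theorem \ref{semistable} says that $[\hat F]-\cot\hat\theta[\a]=\cot\hat\Theta[\a]+[\hat F]$ is nef. In that case $\xi=\cot\hat\theta$, so $\cP$ is this class and $N=0$. Otherwise $\xi>\cot\hat\theta$, so $[\hat F]-\xi[\a]$ is not nef either, and $N\neq0$. Finally, in a class with a smooth semipositive representative, currents with minimal singularities have bounded potentials.
\end{proof}

\subsection{Example: the blowup of $\mathbb P^2$}
Let $X$ be the blowup of $\mathbb P^2$ at a point, with exceptional curve $E$, and let $\ell$ be the pullback of the class of a line. Let $\a$ be any K\"ahler form in $3\ell-2E$, with no symmetry assumed, and let $[\hat F]=11\ell-E$. Then $[\a]^2=5$, $[\a]\cdot[\hat F]=31$ and $[\hat F]^2=120$, so $\cot\hat\Theta=-\frac{115}{62}$. By Yau's theorem \cite{Yau78}, $[\hat F]$ contains a K\"ahler form with $\lambda_1\lambda_2=24>1$. Hence $\HC\neq\emptyset$.

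The class $[\hat F]-s[\a]=(11-3s)\ell+(2s-1)E$ has volume $(11-3s)^2$ for $\frac12\leq s\leq\frac{11}3$, and volume zero for larger $s$. It follows that $\xi=2$, $\cP=5\ell$ and $N=3E$. So for every hypercritical initial potential,
\[
F_{\phi_t}\longrightarrow2\a+R+3[E],\qquad R\in5\ell,\quad\langle R^2\rangle=5\a^2,
\]
as currents on $X$ and smoothly on compact subsets of $X\setminus E$. The limiting phase satisfies $\cot\Theta_*=-2\neq\cot\hat\Theta$.

%==============References==========================
\end{document}
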